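\documentclass{amsart}

\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Fbar}{\bar{\mathbf{F}}_{\ell}}
\newcommand{\Qbar}{\bar{\mathbf{Q}}}
\newcommand{\PP}{\mathbf{P}^{1}(\Q)}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Congruences away from $p$ and Mazur's finite generation conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

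\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$ of conductor $N$, let $F$ be a number
field and let $p$ be a prime. A conjecture going back to Mazur \cite{Mazur}
predicts that $E(F(\mu_{p^{\infty}}))$ is finitely generated. Its analytic
counterpart is that $L(E/F,\chi,1) \neq 0$ for all but finitely many Dirichlet
characters $\chi$ of $p$-power conductor. When $F$ is abelian over $\Q$ these
are theorems of Kato \cite{Kato} and Rohrlich \cite{Rohrlich1,Rohrlich2}. In
this paper we prove them, for $p=2$ and $p=3$, over classes of non-abelian
fields. We make no assumption on ranks or on Iwasawa invariants.

\begin{mainthm} \label{mt1}
Let $p$ be $2$ or $3$. Let $\ell$ be an odd prime at which $E$ has good
ordinary reduction and for which $G_{\Q} \to \GL(T_{\ell}E)$ is surjective. Let
$F/\Q$ be a finite Galois extension such that the commutator subgroup of
$\Gal(F/\Q)$ is an $\ell$-group. Then $E(F(\mu_{p^{\infty}}))$ is finitely
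generated. If $\ell \neq p$, then moreover
$\Sel_{\ell^{\infty}}(E/F(\mu_{p^{n}}))$ is independent of $n$ for large $n$.
\end{mainthm}

The ramification of $F$ is arbitrary. If $E$ has no complex multiplication,
the conditions on $\ell$ hold for a set of primes of density one. Passing to
Galois closures, the theorem applies to every solvable field of degree $\ell$
and to every field $\Q(a_{1}^{1/\ell^{k}},\dots,a_{r}^{1/\ell^{k}})$ with
$a_{i} \in \Q$. For $\ell=3$ it applies to every cubic field.

\begin{mainthm} \label{mt2}
Let $p$ be $2$ or $3$ and let $\ell \nmid 2pN$ be a prime such that $E[\ell]$
is irreducible. Let $F$ be a finite abelian $\ell$-extension of an imaginary
quadratic field, with $\ell$ unramified in $F/\Q$. Then $L(E/F,\chi,1) \neq 0$
for all but finitely many $\chi$ of $p$-power conductor.
\end{mainthm}

The new factors here are $L$-functions of degree four, in a family whose size
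is about the fourth root of the conductor. For arbitrary $p$ and most large
$\ell$ we prove a weaker statement in Section~\ref{sec:allp}, which suffices
for the non-vanishing of the corresponding $p$-adic $L$-function.

Over a non-abelian field, Mazur's control theorem gives finite generation at an
ordinary $p$ when $\Sel_{p^{\infty}}(E/F(\mu_{2p}))$ is finite. The Euler system
of Beilinson--Flach elements \cite{KLZ} treats odd two-dimensional Artin twists,
but needs the non-vanishing of an $L$-value as input. The remaining standard
tool is Kida's formula, in the form given by Hachimori--Matsuno \cite{HM} and
Pollack--Weston \cite{PW}. It applies to $p$-extensions, under the hypothesis
$\mu=0$. Over $\Q$ that hypothesis has recently been established for large $p$
by Geng--Zhai \cite{GZ} and, on the analytic side, for $p=2,3$ by He--Yan
\cite{HY}.

Our starting point is the observation, used systematically in \cite{PW}, that a
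representation of an $\ell$-group has trivial semisimplification modulo $\ell$.
We apply it at a prime $\ell$ different from the prime $p$ of the tower. The
role of the hypothesis $\mu=0$ is then played by the analogue for $E$ of
Washington's theorem \cite{Washington}: almost all twisted $L$-values in the
$p$-tower are $\ell$-adic units. (For an analogue in the CM setting, see
\cite{Lamplugh}.) No finite prime splits completely in the tower, so the local
terms of Kida's formula disappear after twisting by a sufficiently ramified
$\chi$. The vanishing of a Selmer group, or the fact that an $L$-value is a
unit, therefore passes to $\ell$-extensions without loss. The algebraic ascent
is modelled on Iwasawa's \cite{Iwasawa}. The analytic ascent is a
Rankin--Selberg congruence of the kind used by Bouganis \cite{Bouganis} for
Artin twists.

The deep inputs are Kato's divisibility and a theorem of He--Yan on cusps. He
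and Yan deduce from the latter the analogue of Washington's theorem for $p=2,3$,
and remark that it extends to twists. We need twists that may be ramified at
$\ell$ and at the primes dividing $N$, so we give the deduction in
Section~\ref{sec:ms}.

These results fall short of removing the hypothesis $\mu=0$ from Kida's formula.
We prove no new case of Greenberg's conjecture, and we do not obtain
Theorems~\ref{mt1} and~\ref{mt2} for $p \geq 5$. The obstacle in both problems
is a sum of modular symbols over the roots of unity of $\Z_{p}$. Such sums are
the subject of the open Conjecture~1.2 of \cite{HY}.

\section{Modular symbols} \label{sec:ms}

\subsection{Definitions}

Let $f=\sum a_{n}q^{n}$ be the newform attached to $E$. Throughout,
$\ell \nmid 2N$ is a prime such that $E[\ell]$ is irreducible. Fix embeddings
of $\Qbar$ into $\C$ and $\Qbar_{\ell}$. The words \emph{integral} and
\emph{unit}, and all congruences, refer to the second embedding. We write
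$e(z)=e^{2\pi i z}$.

For a cusp form $h$ of weight two and $r \in \PP$, set
$$\{r\}_{h} = 2\pi i \int_{i\infty}^{r} h(z)\,dz, \qquad
\{r\}_{h}^{\pm} = \tfrac{1}{2}\bigl(\{r\}_{h} \pm \{-r\}_{h}\bigr).$$
If $h$ is a newform, choose periods $\Omega_{h}^{\pm}$ so that the values of
$\phi_{h}^{\pm}(r)=\{r\}_{h}^{\pm}/\Omega_{h}^{\pm}$ are integral and include a
unit. When the residual representation is irreducible these are the canonical
periods of \cite{Vatsal}. For $f$ we choose $\Omega^{\pm}=\Omega_{f}^{\pm}$ so
that the values of $\phi_{f}^{\pm}$ generate $\Z$. This choice is independent
of $\ell$.

On functions of period $1$ define operators
$$(u_{b}\phi)(r)=\phi(r+b), \qquad (X_{v}\phi)(r)=\phi(vr), \qquad
N_{v}=\sum_{j \bmod v} u_{j/v}$$
for $b \in \Q/\Z$ and $v$ prime. The operator $N_{v}$ commutes with $X_{w}$ for
$w \neq v$. The Hecke relations for $f$ read
\begin{equation} \label{eq:hecke}
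N_{v}\phi_{f}^{\pm} = (a_{v}X_{v}-\epsilon_{v}X_{v}^{2})\phi_{f}^{\pm},
\end{equation}
where $\epsilon_{v}=0$ if $v \mid N$ and $\epsilon_{v}=1$ otherwise.

For a primitive Dirichlet character $\xi$ of conductor $m$, put
$t_{\xi}=\sum_{b \bmod m}\xi(b)u_{b/m}$. If $\xi$ and $\xi'$ have coprime
conductors, then $t_{\xi\xi'}$ is $t_{\xi}t_{\xi'}$ times a root of unity. With
$\delta=\xi(-1)$ and $\tau(\xi)$ the Gauss sum, Birch's formula is
\begin{equation} \label{eq:birch}
\LL(\xi) := (t_{\xi}\phi_{f}^{\delta})(0) =
\tau(\xi)\,\frac{L(f,\bar{\xi},1)}{\Omega^{\delta}},
\qquad L(f,\bar{\xi},s)=\sum a_{n}\bar{\xi}(n)n^{-s}.
\end{equation}

\subsection{Symbols modulo $\ell$} \label{sec:modl}

A \emph{symbol} of level $M$ is a function $\phi : \PP \to \Fbar$ with
$\phi(\infty)=0$ and
$$\phi(\gamma r)=\phi(r)+\phi(\gamma\infty) \qquad
\text{for all } \gamma \in \Gamma_{1}(M),\ r \in \PP.$$
Then $c_{\phi}(\gamma)=\phi(\gamma\infty)$ is a homomorphism on $\Gamma_{1}(M)$
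with finite image, and it vanishes on the stabilizer of every cusp. For a prime
$v \equiv 1 \pmod{M}$ put
$$(T_{v}\phi)(r)=\phi(vr)+\sum_{j \bmod v}\phi\bigl((r+j)/v\bigr).$$

Let $\V$ be the space of symbols $\phi$, of any level, such that
$T_{v}\phi=a_{v}\phi$ for all primes $v$ congruent to $1$ modulo some integer
depending on $\phi$. It contains the reductions of $\phi_{h}^{\pm}$ for every
newform $h$ which is a twist of $f$. It is stable under $u_{b}$ and $X_{w}$.
Indeed, these operators multiply the level by the square of the denominator of
$b$ and by $w$ respectively, and they commute with $T_{v}$ when
$(v-1)b \in \Z$ and $v \neq w$.

\begin{lemma} \label{lemma:eis}
Let $M \geq 1$.
\begin{enumerate}
\item If $v \equiv 1 \pmod{M}$ is prime, then the cusps $vr$ and $(r+j)/v$
are $\Gamma_{1}(M)$-equivalent to $r$.
\item There is a prime $v \equiv 1 \pmod{M}$ with
$a_{v} \not\equiv v+1 \pmod{\ell}$.
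\end{enumerate}
\end{lemma}
\begin{proof}
Multiplying or dividing a reduced fraction by $v$ changes neither its numerator
nor its denominator modulo $M$. This proves (1).

If (2) fails, then by Chebotarev's theorem $G_{\Q(\mu_{M\ell})}$ acts
unipotently on $E[\ell]$. This subgroup is normal and $E[\ell]$ is irreducible,
so it acts trivially. The image of $G_{\Q}$ is then abelian and preserves the
eigenlines of complex conjugation, a contradiction.
\end{proof}

The following is \cite[Theorem 1.4]{HY}. Its proof uses the congruence subgroup
property.

\begin{theorem}[He--Yan] \label{thm:hy}
Let $\Gamma \subseteq \SL_{2}(\Z)$ have finite index and let $\bar{\Gamma}$ be
the smallest congruence subgroup containing it. Assume that $\Gamma$ is normal
in $\bar{\Gamma}$ with abelian quotient, and that $\Gamma$ contains translation
by $1$ and the stabilizer in $\bar{\Gamma}$ of every cusp. Choose $M$ with
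$\Gamma(M) \subseteq \bar{\Gamma}$. Let $p$ be any prime, let
$s \geq \max(1,\ord_{p}M)$ and let $x_{0}$ be prime to $p$. Then for all large
$n$ the cusps $x/p^{n}$ with $x \equiv x_{0} \pmod{p^{s}}$ meet every
$\Gamma$-orbit in the $\bar{\Gamma}$-orbit of $x_{0}/p^{n}$.
\end{theorem}

\begin{corollary} \label{cor:nonconst}
Let $\phi \in \V$ be non-zero. Let $p$ be any prime, let $s \geq 1$ and let
$x_{0}$ be prime to $p$. Then for all large $n$ the function $\phi$ is not
constant on $\{x/p^{n} : x \equiv x_{0} \pmod{p^{s}}\}$.
\end{corollary}
\begin{proof}
Let $\Gamma$ be the kernel of $c_{\phi}$. If $\Gamma$ were a congruence
subgroup it would contain some $\Gamma_{1}(M)$, since it contains translation
by $1$. Lemma~\ref{lemma:eis}(1) would then give $T_{v}\phi=(v+1)\phi$ for all
primes $v \equiv 1 \pmod{M}$, contradicting Lemma~\ref{lemma:eis}(2). Thus
$\Gamma \neq \bar{\Gamma}$, and $\phi$ is non-constant on every
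$\bar{\Gamma}$-orbit. It is constant on $\Gamma$-orbits, so the result follows
from Theorem~\ref{thm:hy} after increasing $s$.
\end{proof}

We record a form of Ihara's lemma.

\begin{corollary} \label{cor:ihara}
For every prime $v$ and every non-zero $P \in \Fbar[X]$, the operator
$P(X_{v})$ is injective on $\V$.
\end{corollary}
\begin{proof}
We may take $P=X-c$. The case $c=0$ is clear. If $X_{v}\phi=c\phi$ with
$c \neq 0$, then $\phi(x/v^{n})=c^{-n}\phi(0)$ for all integers $x$, so
$\phi=0$ by Corollary~\ref{cor:nonconst}.
\end{proof}

\begin{lemma} \label{lemma:twist}
Let $p \neq \ell$ be prime. Let $\psi$ be a primitive character whose conductor
is divisible by neither $p$ nor $\ell^{2}$. Then
$(p-N_{p})t_{\psi}\phi_{f}^{\pm} \not\equiv 0$.
\end{lemma}
\begin{proof}
Write $\psi=\psi_{0}\psi_{1}$, with conductors $m_{0}$ prime to $\ell$ and
$\ell^{j}$, $j \leq 1$. The group algebra of $\frac{1}{m_{0}}\Z/\Z$ over
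$\Fbar$ is semisimple. Its character $u_{b} \mapsto e(nb)$ sends $t_{\psi_{0}}$
to $\bar{\psi}_{0}(n)\tau(\psi_{0})$, which is non-zero if $n$ is prime to
$m_{0}$. For the other $n$ it kills $\prod_{v \mid m_{0}}(v-N_{v})$. This
product is therefore a multiple of $t_{\psi_{0}}$. If $j=1$, then
$t_{\psi_{1}}$ is a non-zero element of the group algebra of
$\frac{1}{\ell}\Z/\Z$ over $\Fbar$, and so $N_{\ell}$ is a multiple of it.

It thus suffices to show that
$N_{\ell}^{j}\prod_{v \mid pm_{0}}(v-N_{v})\phi_{f}^{\pm} \not\equiv 0$. By
(\ref{eq:hecke}) this function equals
$$(a_{\ell}X_{\ell}-X_{\ell}^{2})^{j}\prod_{v \mid pm_{0}}
(v-a_{v}X_{v}+\epsilon_{v}X_{v}^{2})\,\phi_{f}^{\pm},$$
and Corollary~\ref{cor:ihara} applies.
\end{proof}

\subsection{Unit values} \label{sec:unit}

Let $p \neq \ell$ be a prime and write
$\Z_{p}^{\times}=\Delta \times (1+2p\Z_{p})$ with $\Delta$ finite. Let $\psi$
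be primitive of conductor prime to $p$. Let $k \subset \Fbar$ be the field
generated by $\mu_{2p}$ and the values of $\psi$, and let $p^{s}$ be the number
of $p$-power roots of unity in $k$. Then $[k(\mu_{p^{t}}):k]=p^{t-s}$ for
$t \geq s$.

Let $\chi$ have conductor $p^{n}$ with $n \geq 2s$, and assume that
$\chi(\Delta) \subseteq \{\pm 1\}$. Then $\zeta=\chi(1+p^{n-s})$ has order
$p^{s}$. With $\delta=\psi\chi(-1)$, define for $x \in (\Z/p^{n}\Z)^{\times}$
$$W(x)=\sum_{\eta \in \Delta}\ \sum_{j \bmod p^{s}} \chi(\eta)\,\zeta^{j}\,
(t_{\psi}\phi_{f}^{\delta})\left(\frac{\eta x(1+jp^{n-s})}{p^{n}}\right).$$
The next lemma is the averaging device of \cite{Washington}.

\begin{lemma} \label{lemma:average}
If $\LL(\psi\chi) \neq 0$, then some $W(x)$ is non-zero. If some $W(x)$ is a
unit, then $\LL(\psi\chi)$ is a unit.
\end{lemma}
\begin{proof}
Let $H \subseteq (\Z/p^{n}\Z)^{\times}$ be generated by $\Delta$ and
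$1+p^{n-s}$. The quantity $\chi(x)W(x)$ depends only on the coset $xH$, and up
to a root of unity
$$\LL(\psi\chi)=\sum_{a \bmod p^{n}}\chi(a)(t_{\psi}\phi_{f}^{\delta})(a/p^{n})
=\sum_{xH}\chi(x)W(x).$$
This gives the first claim. Choose the representatives $x$ in $1+2p\Z_{p}$. The
values $\chi(x)$ are then representatives for $\mu_{p^{t}}/\mu_{p^{s}}$, where
$\mu_{p^{t}}=\chi(1+2p\Z_{p})$. Their reductions span $k(\mu_{p^{t}})$ over
$k$, and so form a basis. The reductions of the $W(x)$ lie in $k$, which gives
the second claim.
\end{proof}

For $\psi=1$ and even $\chi$, the following theorem is contained in
\cite[Theorems 1.5 and 1.12]{HY}, and we follow their argument. From now on
\emph{almost all $\chi$} means all but finitely many Dirichlet characters of
$p$-power conductor.

\begin{theorem} \label{thm:unit}
Let $p$ be $2$ or $3$, with $p \neq \ell$. Let $\psi$ be a Dirichlet character
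whose conductor is not divisible by $\ell^{2}$. Then $\LL(\psi\chi)$ is a unit
for almost all $\chi$.
\end{theorem}
\begin{proof}
We may absorb the $p$-part of $\psi$ into $\chi$, and we may fix the sign
$\delta$. Put $\phi=t_{\psi}\phi_{f}^{\delta}$. For a root of unity $z$ of
order $p^{s}$ put $\phi_{z}=\sum_{j \bmod p^{s}}z^{j}u_{j/p^{s}}\phi$. Summing
over all such $z$ gives
$$\sum_{z}\phi_{z}=p^{s-1}(p-N_{p})\phi.$$
By Lemma~\ref{lemma:twist} we can fix $z$ so that the reduction of $\phi_{z}$
is a non-zero element of $\V$.

Given $\chi$ of conductor $p^{n}$, choose $x_{0}$ with $\zeta=z^{x_{0}}$. We
have $\Delta=\{\pm 1\}$ and $\phi(-r)=\chi(-1)\phi(r)$. Hence
$$W(x)=2\sum_{j \bmod p^{s}}\zeta^{j}\phi\Bigl(\frac{x}{p^{n}}+
\frac{xj}{p^{s}}\Bigr)=2\phi_{z}(x/p^{n})
\qquad \text{for } x \equiv x_{0} \pmod{p^{s}}.$$
There are finitely many classes $x_{0}$ modulo $p^{s}$. So by
Corollary~\ref{cor:nonconst} one of these values is a unit once $n$ exceeds a
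bound independent of $\chi$. Now apply Lemma~\ref{lemma:average}.
\end{proof}

\section{Algebraic results} \label{sec:alg}

In this section $p$, $\ell$ and $F$ are as in Theorem~\ref{mt1}, with
$\ell \neq p$. In particular, every $\chi$ of $p$-power conductor has order
prime to $\ell$.

\subsection{Preliminaries} \label{sec:prelim}

We may replace $F$ by $F(\mu_{\ell})$, since this extension has degree prime to
$\ell$ and does not change the commutator subgroup. The Sylow $\ell$-subgroup
of $\Gal(F/\Q)$ is normal. Its fixed field $K$ is abelian over $\Q$, has degree
prime to $\ell$ and contains $\mu_{\ell}$. Let $\Sigma$ consist of $\infty$,
the primes dividing $p\ell N$ and the primes ramified in $F$. Let $\Q_{\Sigma}$
be the maximal extension of $\Q$ unramified outside $\Sigma$.

Put $A=E[\ell^{\infty}]$ and let $\tilde{A}$ be its unramified quotient at
$\ell$. For a character $\chi$ with values in the ring of integers $\O$ of a
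finite extension of $\Q_{\ell}$, write $A_{\chi}=A \otimes \O(\chi)$, and
similarly $\tilde{A}_{\chi}$. For $K \subseteq L \subseteq \Q_{\Sigma}$ define
$$S(L,\chi)=\ker\Bigl(H^{1}(\Q_{\Sigma}/L,A_{\chi}) \to
\prod_{w \mid \ell}H^{1}(L_{w},\tilde{A}_{\chi})\Bigr).$$

Call $\chi$ \emph{generic} if it is non-trivial on the absolute Galois group of
$K_{w}(E[\ell])$ for every finite place $w$ of $K$ over $\Sigma$. Each of these
finitely many groups has open image in $\Gal(\Q(\mu_{p^{\infty}})/\Q)$, so
almost all $\chi$ are generic.

\begin{lemma} \label{lemma:local}
Let $\chi$ be generic, let $L/K$ be a Galois pro-$\ell$ extension and let $w$
be a finite place of $L$ over $\Sigma$. Then $H^{0}(L_{w},A_{\chi})=0$. If
$w \mid \ell$ then $H^{0}(L_{w},\tilde{A}_{\chi})=0$, and if $w \nmid \ell$
then $H^{1}(L_{w},A_{\chi})=0$.
\end{lemma}
\begin{proof}
We may assume that $L/K$ is finite. Since $\chi$ has order prime to $\ell$, its
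reduction remains non-trivial over $L_{w}(E[\ell])$. Thus no subquotient of
$E[\ell]$ has non-zero invariants after twisting by $\chi^{\pm 1}$. This gives
the statements on $H^{0}$. By local duality $H^{2}(L_{w},A_{\chi}[\ell])=0$ as
well. For $w \nmid \ell$ the local Euler characteristic formula then gives
$H^{1}(L_{w},A_{\chi}[\ell])=0$, and hence $H^{1}(L_{w},A_{\chi})=0$.
\end{proof}

\subsection{Abelian fields}

Let $h$ be the newform attached to the twist of $f$ by a character of conductor
prime to $\ell$. Let $\epsilon_{h}$ be its character and let $\alpha_{h}$ be
its unit root at $\ell$. Its $\ell$-adic $L$-function
$L_{\ell}(h) \in \O[[\Z_{\ell}^{\times}]]$ is the measure
\begin{equation} \label{eq:measure}
a+\ell^{n}\Z_{\ell} \longmapsto \alpha_{h}^{-n}
\bigl((1-\epsilon_{h}(\ell)\alpha_{h}^{-1}X_{\ell})
(\phi_{h}^{+}+\phi_{h}^{-})\bigr)(a/\ell^{n}).
\end{equation}
The image of $G_{\Q^{\mathrm{ab}}}$ in $\GL(T_{\ell}E)$ is the commutator
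subgroup $\SL_{2}(\Z_{\ell})$. Hence $h$ satisfies the large image condition
(12.5.2) of \cite{Kato}, and \cite[Theorem 17.4]{Kato} gives the following.

\begin{theorem}[Kato] \label{thm:kato}
The Selmer group of $h$ over $\Q(\mu_{\ell^{\infty}})$ is cotorsion, and the
characteristic ideal of its dual contains $L_{\ell}(h)$.
\end{theorem}

\begin{lemma} \label{lemma:unit}
Let $\psi$ have conductor prime to $\ell$. For almost all $\chi$, the newform
$h$ attached to the twist of $f$ by $\psi\chi$ has
$L_{\ell}(h) \in \O[[\Z_{\ell}^{\times}]]^{\times}$.
\end{lemma}
\begin{proof}
Let $\xi$ be the primitive character inducing $(\psi\chi)^{-1}$ and let $m$ be
its conductor. The form $\sum a_{n}\bar{\xi}(n)q^{n}$ is obtained from $h$ by
deleting the Euler factors at the primes dividing $m$. So for each sign
$\delta$ there is $c_{\delta} \in \Qbar^{\times}$ with
\begin{equation} \label{eq:compare}
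t_{\xi}\phi_{f}^{\delta}=c_{\delta}\,Q\,\phi_{h}^{\delta\xi(-1)}, \qquad
Q=\prod_{v \mid m}\Bigl(1-\frac{a_{v}(h)}{v}X_{v}+
\frac{\epsilon_{h}(v)}{v}X_{v}^{2}\Bigr).
\end{equation}
By Corollary~\ref{cor:ihara} we have $Q\phi_{h}^{\pm} \not\equiv 0$. The left
side of (\ref{eq:compare}) is integral, so $c_{\delta}$ is integral.

Let $\theta$ be a primitive character of conductor $1$ or $\ell$, and take
$\delta=\xi\theta(-1)$. Apply $t_{\theta}$ to (\ref{eq:compare}) and evaluate at
$0$. Each $X_{v}$ becomes the scalar $\bar{\theta}(v)$. We find that
$\LL(\xi\theta)$ is an integral multiple of
$y_{\theta}=(t_{\theta}\phi_{h}^{\theta(-1)})(0)$. By Theorem~\ref{thm:unit},
every $y_{\theta}$ is a unit for almost all $\chi$.

The integral of $\theta$ against $L_{\ell}(h)$ is $\alpha_{h}^{-1}y_{\theta}$
for $\theta \neq 1$. For $\theta=1$ it is
$$(1-\xi(\ell)\alpha_{f}^{-1})(1-\bar{\xi}(\ell)\alpha_{f}^{-1})\,y_{1}.$$
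The order of $\chi(\ell)$ in $\Fbar^{\times}$ tends to infinity with the
conductor of $\chi$, so the first two factors are also units for almost all
$\chi$. Then $L_{\ell}(h)$ lies in no maximal ideal of
$\O[[\Z_{\ell}^{\times}]]$.
\end{proof}

\begin{proposition} \label{prop:base}
We have $S(K(\mu_{\ell^{\infty}}),\chi)=0$ for almost all $\chi$.
\end{proposition}
\begin{proof}
Let $\chi$ be generic and let $K'$ be the extension of $K$ cut out by $\chi$.
Put $Y=\Sel_{\ell^{\infty}}(E/K'(\mu_{\ell^{\infty}}))$. Over this field the
local Kummer image is zero away from $\ell$. At $\ell$ it is the kernel of the
map induced by $A \to \tilde{A}$ \cite[Proposition 2.4]{Greenberg}. The degree
$[K':\Q]$ is prime to $\ell$. By the last assertion of Lemma~\ref{lemma:local},
restriction therefore identifies $S(K(\mu_{\ell^{\infty}}),\chi)$ with an
eigenspace of $Y \otimes \O$. This eigenspace is a direct summand.

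After enlarging $\O$, it is a direct sum of Selmer groups over
$\Q(\mu_{\ell^{\infty}})$ of twists of $f$ by characters $(\psi\chi)^{\pm 1}$,
with $\psi$ a character of $\Gal(K/\Q)$ unramified at $\ell$. For almost all
$\chi$ it is thus finite, by Theorem~\ref{thm:kato} and Lemma~\ref{lemma:unit}.

Finally, $Y$ is cotorsion by Theorem~\ref{thm:kato}, and $E(K')[\ell]=0$. Under
these two conditions $Y$ has no proper Iwasawa submodule of finite index
\cite[Proposition 4.14]{Greenberg}. So a finite direct summand of
$Y \otimes \O$ is zero.
\end{proof}

\subsection{Extensions} \label{sec:ext}

\begin{theorem} \label{thm:alg}
For almost all $\chi$, we have $S(L,\chi)=0$ for every Galois pro-$\ell$
extension $L$ of $K$ contained in $\Q_{\Sigma}$.
\end{theorem}
\begin{proof}
Let $\chi$ be generic and put $P=\Gal(L/K)$. By Lemma~\ref{lemma:local} we have
$H^{0}(L,A_{\chi})=0$, so restriction identifies
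$H^{1}(\Q_{\Sigma}/K,A_{\chi})$ with $H^{1}(\Q_{\Sigma}/L,A_{\chi})^{P}$. By
the same lemma,
$H^{1}(K_{w},\tilde{A}_{\chi}) \to H^{1}(L_{w},\tilde{A}_{\chi})$ is injective
for $w \mid \ell$. Hence
$$S(K,\chi) \cong S(L,\chi)^{P}.$$
Taking $L=K(\mu_{\ell^{\infty}})$, Proposition~\ref{prop:base} shows that
$S(K,\chi)=0$ for almost all $\chi$. For these $\chi$ and any $L$, the discrete
$\ell$-primary module $S(L,\chi)$ has no invariants under the pro-$\ell$ group
$P$. It is therefore zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt1} for $\ell \neq p$]
Put $F_{n}=F(\mu_{p^{n}})$. The group $\Gal(F_{n}/F)$ has order prime to
$\ell$, and each of its characters is the restriction of some $\chi$. Kummer
classes have zero image in the local cohomology of $\tilde{A}$, because the
reduction of $E$ has finitely many points over a finite field. So we have
injections
$$\bigl(\Sel_{\ell^{\infty}}(E/F_{n}) \otimes \O(\chi)\bigr)^{\Gal(F_{n}/F)}
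\hookrightarrow S(F,\chi).$$
Choose $n_{0}$ so that the exceptions to Theorem~\ref{thm:alg} all have
conductor dividing $p^{n_{0}}$. For $n \geq n_{0}$ the group
$\Gal(F_{n}/F_{n_{0}})$ then acts trivially on $\Sel_{\ell^{\infty}}(E/F_{n})$.
As its order is prime to $\ell$, this Selmer group equals
$\Sel_{\ell^{\infty}}(E/F_{n_{0}})$.

In particular $E(F_{\infty}) \otimes \Q=E(F_{n_{0}}) \otimes \Q$. The torsion
subgroup of $E(F_{\infty})$ is finite \cite{Ribet}, say of order $t$. For
$x \in E(F_{\infty})$ and $\sigma \in \Gal(F_{\infty}/F_{n_{0}})$ the point
$\sigma x-x$ is torsion, so $tx \in E(F_{n_{0}})$. Thus $E(F_{\infty})$ is
finitely generated.
\end{proof}

The integer $n_{0}$ depends on $F$ only through $K$ and $\Sigma$.

\section{Analytic results} \label{sec:an}

We return to the assumption that $\ell \nmid 2N$ and that $E[\ell]$ is
irreducible. The reduction at $\ell$ may be supersingular.

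\subsection{Periods}

Let $R$ be a multiple of $N$ prime to $\ell$. For
$H \in M_{2}(\Gamma_{0}(R))$ define
$$I(H)=\frac{8\pi^{2}i}{\Omega^{+}\Omega^{-}}
\int_{\Gamma_{0}(R)\backslash\mathfrak{H}}H(z)\overline{f(z)}\,dx\,dy.$$

\begin{lemma} \label{lemma:integral}
If the Fourier coefficients of $H$ are integral elements of a number field,
then $I(H)$ is integral. Consequently $H \equiv H'$ implies
$I(H) \equiv I(H')$.
\end{lemma}
\begin{proof}
Write $\langle\ ,\ \rangle$ for the unnormalized Petersson product on
$\Gamma_{0}(N)$. The integral defining $I(H)$ equals $\langle H_{0},f\rangle$,
where $H_{0}$ is the trace of $H$ to $\Gamma_{0}(N)$. Since $\ell \nmid R$, the
$q$-expansion principle \cite[Section 1.6]{Katz} shows that $H$ has an integral
expansion at every cusp. So $H_{0}$ has integral coefficients.

By Lemma~\ref{lemma:eis}, choose a prime $v \equiv 1 \pmod{N}$ such that
$a_{v}-v-1$ is a unit. The operator $T_{v}-v-1$ kills the Eisenstein series of
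level $N$, and so sends $H_{0}$ to an integral cusp form. It follows that
$r_{f}\langle H_{0},f\rangle/\langle f,f\rangle$ is integral, where $r_{f}$ is
the congruence number of $f$.

Let $\Lambda_{f}$ be the lattice of periods $\{\gamma\infty\}_{f}$ with
$\gamma \in \Gamma_{0}(N)$, and let $m_{f}$ be the degree of
$X_{0}(N) \to \C/\Lambda_{f}$. Then $4\pi^{2}\langle f,f\rangle$ is $m_{f}$
times the covolume of $\Lambda_{f}$. By Lemma~\ref{lemma:eis}(1) we have
$(a_{v}-v-1)\{r\}_{f} \in \Lambda_{f}$ for every $r$. As $\ell$ is odd,
$\Omega^{+}$ and $\Omega^{-}$ therefore form a basis of
$\Lambda_{f} \otimes \Z_{(\ell)}$. Hence $I(H)$ is a unit times
$m_{f}\langle H_{0},f\rangle/\langle f,f\rangle$. To finish we use
\cite[Theorem 2.1]{ARS}, which states that $\ord_{\ell}m_{f}=\ord_{\ell}r_{f}$
whenever $\ell^{2} \nmid N$.
\end{proof}

\subsection{The congruence}

Let $p \neq \ell$ be any prime. Let $K$ now be an imaginary quadratic field,
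with quadratic character $\varepsilon$. Let $F/K$ be a finite abelian
$\ell$-extension, with $\ell$ unramified in $F/\Q$. Let $\Sigma$ be the set of
primes dividing $pN$ or ramified in $F$. A superscript $\Sigma$ means that the
Euler factors over $\Sigma$ are omitted. We have
\begin{equation} \label{eq:artin}
L(E/F,\chi,s)=\prod_{\varphi}L(E/K,\varphi\chi,s),
\end{equation}
where $\varphi$ runs over the characters of $\Gal(F/K)$ and $\chi$ is composed
with the norm. Each factor is holomorphic at $s=1$.

\begin{proposition} \label{prop:cong}
For every $\varphi$ and every $\chi$ of $p$-power conductor, the two sides of
$$\frac{L^{\Sigma}(E/K,\varphi\chi,1)}{\Omega^{+}\Omega^{-}} \equiv
\frac{L^{\Sigma}(f,\chi,1)\,L^{\Sigma}(f,\varepsilon\chi,1)}
{\Omega^{+}\Omega^{-}}$$
are integral and the congruence holds.
\end{proposition}
\begin{proof}
Let $R$ be a sufficiently high power of the product of the primes in $\Sigma$.
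The theta series
$$G_{\varphi}=\sum_{(\mathfrak{a},R)=1}\varphi(\mathfrak{a})
\chi(\mathbf{N}\mathfrak{a})q^{\mathbf{N}\mathfrak{a}}=\sum b_{n}q^{n}$$
is a modular form of weight one on $\Gamma_{0}(R)$. Its character is the odd
character $\nu(n)=\varepsilon(n)\varphi(n\O_{K})\chi(n)^{2}$ modulo $R$.
Comparing Euler factors gives
$$L^{\Sigma}(E/K,\varphi\chi,s)=L^{\Sigma}(\nu,2s-1)\sum a_{n}b_{n}n^{-s}.$$
By Rankin's unfolding, as in \cite{Shimura},
$$\frac{\Gamma(s)}{(4\pi)^{s}}L^{\Sigma}(E/K,\varphi\chi,s)=
\int_{\Gamma_{0}(R)\backslash\mathfrak{H}}\overline{f(z)}\,G_{\varphi}(z)\,
\EE(z,s)\,y^{s-1}\,dx\,dy,$$
where
$$\EE(z,s)=\frac{1}{2}\sum_{(m,n) \neq (0,0)}
\frac{\nu(n)}{(mRz+n)\,|mRz+n|^{2s-2}}.$$
The analytic continuation of this series to $s=1$ is Hecke's holomorphic
Eisenstein series $2\pi i\,\EE_{\varphi}$, with
$$\EE_{\varphi}=\frac{1}{R}\sum_{a \in (\Z/R\Z)^{\times}}\nu(a)
\Bigl(\frac{1}{4}\cdot\frac{e(a/R)+1}{e(a/R)-1}-
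\sum_{m,j \geq 1}e(aj/R)\,q^{mj}\Bigr).$$
Therefore
$$L^{\Sigma}(E/K,\varphi\chi,1)/\Omega^{+}\Omega^{-}=
I(G_{\varphi}\EE_{\varphi}).$$

Since $\ell \nmid 2R$, both $G_{\varphi}$ and $\EE_{\varphi}$ have integral
coefficients. The values of $\varphi$ are congruent to $1$, so the formulas
above show that $G_{\varphi}\EE_{\varphi} \equiv G_{1}\EE_{1}$. Now apply
Lemma~\ref{lemma:integral}.
\end{proof}

\begin{corollary} \label{cor:crit}
Suppose that $\chi$ and $\varepsilon\chi$ are ramified at $p$, and that:
\begin{enumerate}
\item $\LL(\bar{\chi})$ and $\LL(\varepsilon\bar{\chi})$ are units;
\item $\chi(v)$ has order greater than $\ell^{2}$ in $\Fbar^{\times}$ for every
$v \in \Sigma$ other than $p$.
\end{enumerate}
Then $L(E/K,\varphi\chi,1) \neq 0$ for every $\varphi$.
\end{corollary}
\begin{proof}
Let $\xi$ be $\chi$ or $\varepsilon\chi$. The Euler factor
$1-a_{v}\xi(v)/v+\epsilon_{v}\xi(v)^{2}/v$ at $v \in \Sigma$ can fail to be a
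unit only if $\xi(v)$ reduces into $\F_{\ell^{2}}^{\times}$. This is excluded
by (2). The two characters $\xi$ have opposite signs, and their Gauss sums are
units. By (\ref{eq:birch}) and (1), the right side in
Proposition~\ref{prop:cong} is thus a unit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt2}]
For almost all $\chi$, condition (1) of Corollary~\ref{cor:crit} holds by
Theorem~\ref{thm:unit}. So does condition (2), since each prime $v \neq p$
topologically generates an open subgroup of $\Z_{p}^{\times}$. The theorem
follows from (\ref{eq:artin}).
\end{proof}

\section{Additional results}

\subsection{Arbitrary $p$} \label{sec:allp}

For $p \geq 5$ the sum over $\Delta$ in $W(x)$ is not controlled by
Theorem~\ref{thm:hy}. When $\ell$ is large we can instead use the fact that a
small non-zero algebraic integer is a unit at most places over $\ell$. This idea
is taken from \cite{GZ} and \cite{PT}, where it is applied with $\ell=p$.

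\begin{theorem} \label{thm:allp}
Fix $E$, an imaginary quadratic field $K$ and a prime $p$ unramified in $K$.
The following holds for all $\ell$ in a set of primes of density one. Let $F/K$
be a finite abelian $\ell$-extension which is unramified over $\ell$ and over
all rational primes greater than $\exp(\ell^{1/10})$. Then
$L(E/F,\chi,1) \neq 0$ for some non-trivial character $\chi$ of the cyclotomic
$\Z_{p}$-extension of $\Q$.
\end{theorem}
\begin{proof}
We may discard finitely many $\ell$. So assume that $\ell \nmid 2pN$, that
$\ell$ is unramified in $K$ and that $E[\ell]$ is irreducible. Use the notation
of Section~\ref{sec:unit} with $\psi \in \{1,\varepsilon\}$, so that
$k=\F_{\ell}(\mu_{2p})$. The primes $\ell$ with $s \geq s_{0}$ have density
$O(p^{-s_{0}})$. Hence $p^{s} \leq \ell^{1/8}$ on a set of density one. Take a
large $\ell$ in this set and put $n=\lfloor\ell^{1/8}\rfloor$, so that
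$n \geq 2s$. We consider characters $\chi$ of conductor $p^{n}$ which are
trivial on $\Delta$.

For these characters $W(x)=w_{\psi,x}(\zeta)$, where $w_{\psi,x} \in \Z[X]$ has
degree less than $p^{s}$ and does not depend on $\chi$. Expanding $a/b$ as a
continued fraction gives $\phi_{f}^{\pm}(a/b)=O(\log 2b)$. So the coefficients
of $w_{\psi,x}$ are bounded by $Cn$, with $C$ depending only on $E$, $K$ and
$p$.

By Rohrlich's theorem \cite{Rohrlich1,Rohrlich2}, $\LL(\psi\chi) \neq 0$ once
$n$ is large. By Lemma~\ref{lemma:average} we can then choose, for each $\psi$,
an $x$ with $w_{\psi,x}(\zeta) \neq 0$. This algebraic integer has
$d=p^{s-1}(p-1)$ conjugates $w_{\psi,x}(\zeta')$, each of absolute value at most
$Cnp^{s}<\ell^{1/2}$. Its norm therefore has $\ell$-adic valuation less than
$d/2$. Since $\ell$ is unramified in $\Q(\zeta)$, fewer than $d/2$ of the
conjugates are non-units.

So some $\zeta'$ of order $p^{s}$ gives a unit for both choices of $\psi$.
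Choose $\chi$ with $\bar{\chi}(1+p^{n-s})=\zeta'$. By
Lemma~\ref{lemma:average}, condition (1) of Corollary~\ref{cor:crit} holds.

Let $v \in \Sigma$ be different from $p$. The power of $p$ dividing
$v^{\#\Delta}-1$ is less than $v^{p}$, so $\chi(v)$ has order at least
$p^{n}/v^{p}$. Since $v \leq \exp(\ell^{1/10})$, this exceeds $\ell^{2}$ for
large $\ell$. Thus condition (2) holds as well, and (\ref{eq:artin}) completes
the proof.
\end{proof}

When $E$ is ordinary at $p$, it follows that the cyclotomic $p$-adic
$L$-function of $E/K$ twisted by any $\varphi$ is not identically zero. This
includes ring class characters of root number $-1$, for which its value at the
trivial character vanishes.

\subsection{The case $\ell=p$}

It remains to prove Theorem~\ref{mt1} for $\ell=p=3$. This case is a direct
combination of \cite{HY}, \cite{Kato} and \cite{HM}.

Let $K$ be as in Section~\ref{sec:prelim}. Let $h$ be the newform attached to
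the twist of $f$ by a character of $\Gal(K/\Q)$ unramified at $3$.
Corollaries~\ref{cor:nonconst} and~\ref{cor:ihara} hold at every prime. They
show that the even and odd parts of the measure (\ref{eq:measure}) both have
non-zero reduction. Since $\Z_{3}^{\times}=\{\pm 1\} \times (1+3\Z_{3})$, these
parts are the two components of $L_{3}(h)$.

By Theorem~\ref{thm:kato}, the $3$-primary Selmer group of $E$ over
$K(\mu_{3^{\infty}})$ is therefore cofinitely generated over $\Z_{3}$. This
property passes to finite Galois $3$-extensions \cite[Corollary 3.4]{HM}. So
$E(F(\mu_{3^{\infty}}))$ has finite rank, and finite generation follows as in
Section~\ref{sec:ext}.

\subsection{Cubic fields}

\begin{corollary} \label{cor:cubic}
Assume that $E$ has good ordinary reduction at $3$ and that
$G_{\Q} \to \GL(T_{3}E)$ is surjective. Then $E(L(\mu_{2^{\infty}}))$ and
$E(L(\mu_{3^{\infty}}))$ are finitely generated for every cubic field $L$. If
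the discriminant of $L$ is negative and prime to $3$, then
$L(E/L,\chi,1) \neq 0$ for all but finitely many $\chi$ of $2$-power conductor.
\end{corollary}
\begin{proof}
The first statement is Theorem~\ref{mt1} for the Galois closure $F$ of $L$. In
the second, $F$ is a cyclic cubic extension of an imaginary quadratic field $K$,
and $L(E/L,\chi,s)=L(E/\Q,\chi,s)\,L(E/K,\varphi\chi,s)$ with $\varphi$
non-trivial. Both factors are non-zero at $s=1$ for almost all $\chi$, by
Theorem~\ref{mt2} and (\ref{eq:artin}).
\end{proof}

For an example, take the curve $E : y^{2}+y=x^{3}+x^{2}$, which has
discriminant $-43$ and rank one. Its Selmer groups are infinite over every
number field, so the control theorem alone does not apply. We have $a_{3}=-2$,
so $E$ is ordinary at $3$. We also have $a_{2}=-2$, and $X^{2}+2X+2$ is
irreducible modulo $3$, so $E[3]$ is irreducible. Inertia at $43$ supplies a
transvection of $T_{3}E$ which is non-trivial modulo $3$. Its conjugates
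topologically generate $\SL_{2}(\Z_{3})$, and so the $3$-adic representation is
surjective. Corollary~\ref{cor:cubic} thus applies to $E$, although $E$ is
supersingular at $2$. In particular, $E(\Q(\sqrt[3]{m},\mu_{2^{\infty}}))$ is
finitely generated for every integer $m$.

\end{document}
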